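\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\ee}{\mathrm e}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\cqfd}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
\textbf{QUASILINEAR DIFFUSION BEYOND THE DUPREE TIME}\\
\textbf{IN A SELF-CONSISTENT PLASMA}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Vlasov--Poisson system along a magnetic field, driven by a random
electric field of size $\epsilon$, with a coupling of arbitrary strength. The
linearization behind quasilinear theory loses its justification at the Dupree
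time $\epsilon^{-2/3}$. We prove that the screened quasilinear flux remains
exact at leading order after that time. Without collisions this holds up to
times $\epsilon^{-\alpha}$, $\alpha<10/11$. With model elastic collisions, which
may be much rarer than one per Dupree time, it holds on the whole heating time
$\epsilon^{-2}$ and yields a nonlinear Spherical Harmonics Expansion (SHE) model.
\end{abstract}

\section{Introduction}

The heating of a magnetically confined plasma by waves is computed with
quasilinear theory \cite{VVS,DP}, which replaces a weak random electric field by
a diffusion in velocity. The plasma reacts to such a field and screens it. Our aim
is to justify the theory when this reaction is kept, in a regime where the
fluctuations cannot be computed by linearization.

Consider a column of electrons aligned with a uniform magnetic field. Their
position and velocity along the field are $x\in\T=\R/2\pi\mathbb Z$ and $u\in\R$.
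Across the field they are held by a harmonic potential:
$\dot y=w$, $\dot w=Bw^\perp-y$, with $y,w\in\R^2$. We write
\[
\xi=(u,y,w)\in\R^5,\qquad a=\frac{u^2}2,\qquad \mu=\frac{|y|^2+|w|^2}2,\qquad e=a+\mu .
\]
The electric field is longitudinal and uniform across the column. For a
distribution $f(t,x,u,\mu)$ the transverse motion drops out, whatever $B$ is, and
our equation is
\begin{equation}\label{vlasov}
df+(u\,\partial_xf+E\,\partial_uf)\,dt+\epsilon\,\partial_uf\circ dW=\gamma(\Pi f-f)\,dt .
\end{equation}
Here $\epsilon\,dW(t,x)$ is the external field, white in time, and $E$ is the field
created by the density $\rho=\int f\,d\xi$. The operator $\Pi$ averages over $x$
and over the sphere $|\xi|^2=2e$. Thus, at rate $\gamma\ge0$, an electron is sent
to a random point of its energy shell.

For a prescribed random field the diffusion limit is well understood: see Kesten
and Papanicolaou \cite{KP} and Poupaud and Vasseur \cite{PV}. Loeper and Vasseur
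\cite{LV} treated a strong magnetic field and obtained a linear diffusion in
energy, of the type known as a SHE model \cite{BD}. They left the Poisson coupling
aside. Bardos and Besse \cite{BB1,BB2} took up the self-consistent problem. They
found obstructions to a diffusion limit, and proved convergence for prescribed
stochastic fields. For the driven self-consistent system the screened quasilinear
equation has been derived formally, see Chavanis \cite{Ch} and Banik,
Bhattacharjee and Sengupta \cite{BBS}.

The difficulty can be read on the time scales. In a time $t$ the noise changes a
velocity by $\epsilon t^{1/2}$ and a position by $\epsilon t^{3/2}$. Heating takes
a time $\epsilon^{-2}$, but an electron is a wavelength away from its free orbit as
early as the Dupree time $\epsilon^{-2/3}$ \cite{Du1}. From then on, the terms
which the theory discards are formally as large as those it keeps. For the
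beam--plasma instability, Adam, Laval and Pesme \cite{ALP,LP} concluded that the
quasilinear coefficients must be changed by a factor of order one. Liang and
Diamond \cite{LD} objected on the ground of momentum conservation; see \cite{Es}
for a review. Why the theory seems to work in strongly nonlinear situations is
described as an open question in \cite{BBS}.

We answer this question for the driven system (\ref{vlasov}), in a range of
parameters which extends past the Dupree threshold by a power of $\epsilon$. For
$\gamma=\epsilon^\alpha$, $\alpha<4/5$, the limit in the time $\tau=\epsilon^2t$ is
\begin{equation}\label{she}
\varrho(e)\,\partial_\tau F=\partial_e\big(A_F(e)\,\partial_eF\big),
\end{equation}
where $\varrho$ is the density of states and $A_F$ is the quasilinear coefficient,
screened by the dielectric function of $F$ itself. When $\alpha>2/3$, the number of
Dupree times between two collisions tends to infinity. For $\gamma=0$ we obtain
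the quasilinear flux up to times $\epsilon^{-\alpha}$, $\alpha<10/11$. We know of
no earlier proof of a quasilinear law for a self-consistent Vlasov equation in
which free flights outlast the Dupree time. The collisionless problem on the full
time $\epsilon^{-2}$ is not solved here. We reduce it to an upper bound on the
fluctuations.

The proof never identifies the fluctuations. It rests on an exact formula: the
self-consistent flux is the time derivative of a quadratic expression in smooth
velocity averages, plus the quasilinear term, plus a cubic remainder. This is a
normal form in the spirit of Shatah \cite{Sh}. The cancellation behind it is known
in physics, as the vanishing of the Lenard--Balescu operator in one dimension
\cite{EF} and as the balance between diffusion and drag of phase space clumps
\cite{Du2,LD}. To bound the remainder we use Gardner's rearrangement argument
\cite{Ga} and velocity averaging in the manner of DiPerna and Lions \cite{DL}.

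Section \ref{results} contains the statements. Section \ref{calcul} describes the
diffusion parameter, and Section \ref{proof} is devoted to the proofs.

\section{Results}\label{results}

The measure $dx$ has mass one. We normalize $d\xi$ so that $d\xi=du\,\mu\,d\mu$.
On functions of $e$ it becomes $\varrho(e)\,de$, with
$\varrho(e)=\int(e-u^2/2)_+du=\frac23(2e)^{3/2}$. An index $k$ denotes a Fourier
coefficient in $x$, and $\hat q(\eta)=\int q(u)\ee^{-i\eta u}du$. Even functions of
$u$ are also regarded as functions of $a$. We assume:
\begin{itemize}
\item[(H1)] $E_0=0$ and $E_k=-ik\phi_k\rho_k$, where
$\phi_k=\lambda/(k^2+k_0^2)$, with $\lambda>0$ and $k_0\ge0$.
\item[(H2)] $W=\sum_{k\ne0}\sigma_k\beta_k(t)\ee^{ikx}$. The sum is finite,
$\sigma_{-k}=\sigma_k\in\R$, and $D_0:=\sum_{k>0}\sigma_k^2>0$. The $\beta_k$,
$k>0$, are independent complex Brownian motions with $\E|\beta_k(t)|^2=t$, and
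$\beta_{-k}=\overline{\beta_k}$.
\item[(H3)] $f|_{t=0}=F^0(e)$ is a smooth probability density with
$0<F^0\le C(1+e)^{-5}$.
\end{itemize}
The case $k_0=0$ of (H1) is the Poisson equation, and $k_0>0$ accounts for the
finite radius of the column. The coupling $\lambda$ is fixed and arbitrary.
Hypothesis (H3) does not ask $F^0$ to be monotone or close to a Maxwellian.

For fixed $\epsilon$ the Cauchy problem is classical. The characteristics
\begin{equation}\label{car}
dX=U\,dt,\qquad dU=E(t,X)\,dt+\epsilon\,dW(t,X)
\end{equation}
form an ordinary Hamiltonian system in the variables $(X,U-\epsilon W(t,X))$, and
$E$ is bounded by the mass. So on each sample path the decay in (H3) propagates,
$\rho$ is bounded and $E$ is Lipschitz. The usual iteration gives a unique global
adapted solution. We denote by $h=\int f\mu\,d\mu$ its longitudinal marginal.

We call \emph{profile} a bounded probability density $F(e)$ on $\R^5$ with
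unbounded support. To a profile we attach
\[
H_F=\int_a^\infty(e-a)F\,de,\qquad N_F=-\partial_aH_F=\int_a^\infty F\,de>0,
\qquad K_F(\eta)=\eta\hat H_F(\eta).
\]
The function $H_F$ is the marginal of $F$. The dielectric function is
\begin{equation}\label{diel}
\mathcal E_k(z)=1+\phi_k\int_0^\infty K_F(\eta)\ee^{i\eta z}d\eta
=1-\phi_k\int_\R\frac{\partial_uH_F}{u-z}\,du,\qquad \Imm z>0 .
\end{equation}
It extends continuously to the real axis (Lemma \ref{penrose}), and we set
\begin{equation}\label{coef}
D_F(u)=\sum_{k>0}\frac{\sigma_k^2}{|\mathcal E_k(u)|^2},\qquad
A_F(e)=\int_\R\Big(e-\frac{u^2}2\Big)_+u^2D_F(u)\,du .
\end{equation}
A \emph{weak solution} of (\ref{she}) is a path of profiles $F_\tau$, weakly
continuous in $L^1$ and bounded in $L^\infty$, such that for all
$\varphi\in C^\infty_c([0,\infty))$
\begin{equation}\label{weak}
\int(F_\tau-F^0)\varphi\,d\xi=\int_0^\tau\!\!\int_0^\infty
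F_{\tau'}\,\partial_e\big(A_{F_{\tau'}}\partial_e\varphi\big)\,de\,d\tau' .
\end{equation}

\begin{theo}\label{th1}
Assume (H1)--(H3). Let $T>0$ and $\gamma=\epsilon^\alpha$ with $0<\alpha<4/5$. Then
(\ref{she}) has a unique weak solution on $[0,T]$. For every bounded measurable
$\varphi(e)$,
\[
\sup_{\tau\le T}\Big|\iint\big(f(\tau/\epsilon^2)-F_\tau\big)\varphi\,dx\,d\xi\Big|
+\sup_{\tau\le T}\big\|h(\tau/\epsilon^2)-H_{F_\tau}\big\|_{L^2(\T\times\R)}
\]
tends to $0$ in probability as $\epsilon\to0$.
\end{theo}

When $\gamma=0$, the marginal $h$ solves the driven one-dimensional Vlasov--Poisson
system. Quasilinear theory then predicts $\partial_\tau H=\partial_u(D\,\partial_uH)$.
We shall use this equation in Fourier variables, where it makes sense for any
probability measure. Write $(p*q)(\eta)=\int_0^\eta p(\eta-s)q(s)\,ds$. For a
function $p$ on $[0,\infty)$ with $|p|\le1$, put $K=\eta p$ and
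\begin{equation}\label{defQ}
\Q[p]=-\eta\sum_{k>0}\sigma_k^2\,r_k,\qquad\mbox{where}\quad r_k+\phi_kK*r_k=K .
\end{equation}
By Lemma \ref{penrose}, $\Q[\hat H_F]$ is the Fourier transform of
$\partial_u(D_F\partial_uH_F)$. We measure the fluctuations by
\[
M_R(t)^2=\sum_{k\ne0}\Big(|\rho_k(t)|^2+\int_{-R}^R|\hat h_k(t,\eta)|^2d\eta\Big).
\]

\begin{theo}\label{th2}
Assume (H1), (H2) and $\gamma=0$.

(i) Assume also (H3). Let $T_\epsilon=\epsilon^{-\alpha}$ with $0<\alpha<10/11$,
and $H^0=H_{F^0}$. For every real Schwartz function $\psi(u)$ with $\hat\psi$
compactly supported,
\[
\int_0^1\Big|\frac1{\epsilon^2T_\epsilon}\iint\big(h(\tau T_\epsilon)-H^0\big)\psi\,dx\,du
+\tau\int D_{F^0}\,\partial_uH^0\,\partial_u\psi\,du\Big|\,d\tau\to0
\]
in probability.

(ii) Let $h|_{t=0}=H^0(u)\le C(1+|u|)^{-6}$ be any smooth probability density.
Suppose that for every $R$
\begin{equation}\label{cond}
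\int_0^{T/\epsilon^2}M_R(t)^3\,dt\to0\quad\mbox{in probability.}
\end{equation}
Then $\partial_\tau p=\Q[p]$, $p(0)=\hat H^0$, has a unique solution on $[0,T]$
with $|p|\le1$. For every $R$, $\hat h_0(\tau/\epsilon^2)$ converges to it in
$L^1(0,T;L^2(0,R))$, in probability.
\end{theo}

Remark: linear response predicts $M_R\sim\epsilon$, whereas (\ref{cond}) only asks
for $M_R\ll\epsilon^{2/3}$ in cubic mean. So nonlinear effects which change the
size of the fluctuations by a bounded factor cannot change the limit equation. We
do not claim that the exponents $4/5$ and $10/11$ are optimal. The proof of Theorem
\ref{th1} uses the average over $x$ in $\Pi$, and the weight $\mu$ which comes from
the transverse confinement.

\section{Explicit form of the diffusion parameter}\label{calcul}

The function $\hat H_F$ is the Fourier transform in $\R^5$ of the radial function
$F$, restricted to an axis. Hence $|\hat H_F|\le\|F\|_{L^1}$ and
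$\|\eta^2\hat H_F\|_{L^2}=c\|F\|_{L^2}$. It follows that, for $F$ of any sign,
\begin{equation}\label{radon}
\|K_F\|_{L^1}+\|(1+|\eta|)K_F\|_{L^2}\le C\|F\|_{L^1\cap L^2}.
\end{equation}

\begin{lemme}\label{penrose}
Let $\K$ be a set of profiles which is bounded in $L^\infty$ and weakly compact in
$L^1$. The maps $F\mapsto K_F\in L^1$ and $F\mapsto H_F\in L^2$ are continuous on
$\K$. Uniformly for $F\in\K$, $k\neq0$ and $\Imm z\ge0$,
\[
|\mathcal E_k(z)|\ge c,\qquad c\le D_F\le C,\qquad \|\partial_uD_F\|_{L^2}\le C,
\qquad N_F(a)\ge n(a)>0 .
\]
Moreover $\Q[\hat H_F]$ is the Fourier transform of $\partial_u(D_F\partial_uH_F)$
on $\eta>0$.
\end{lemme}

\pf Weak convergence of $F$ gives bounded pointwise convergence of $\hat H_F$, and
(\ref{radon}) controls large $\eta$. This proves the continuity. The lower bound on
$N_F(a)$ follows from compactness.

Write $\tilde q(z)=\int_0^\infty q(\eta)\ee^{i\eta z}d\eta$. The function
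$\tilde K_F$ is continuous on $\Imm z\ge0$ and tends to $0$ at infinity, uniformly
on $\K$. We follow Penrose \cite{Pe}. Since $\partial_uH_F=-uN_F$ is odd,
\[
\tilde K_F(z)=\int\frac{u^2N_F}{u^2-z^2}\,du\quad(\Imm z>0),\qquad
\Imm\tilde K_F(u)=-\pi\,\partial_uH_F(u)\quad(u\in\R).
\]
So $\tilde K_F(z)$ is real only on the imaginary axis, where it is nonnegative.
Thus $1+\phi\tilde K_F$ has no zero for $0\le\phi\le\phi_1$, and compactness gives
$|\mathcal E_k|\ge c$. The bounds on $D_F$ then follow from (\ref{radon}).

By the Paley--Wiener theorem, $r_k\in L^2(0,\infty)$ and
$\tilde r_k=\tilde K_F/\mathcal E_k$. Extend $r_k$ by
$r_k(-\eta)=-\overline{r_k(\eta)}$. The inverse Fourier transform of $ir_k$ is
\[
-\frac1\pi\Imm\frac{\tilde K_F}{1+\phi_k\tilde K_F}
=\frac{\partial_uH_F}{|\mathcal E_k|^2}.
\]
Multiplying by $\sigma_k^2$, summing and differentiating gives the last claim.\cqfd

Screening makes the diffusion depend on the velocity although the forcing is white.
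As an illustration, formula (\ref{diel}) with $\hat H=\ee^{-|\eta|}$ (which decays
too slowly in $u$ for (H3)) gives
\[
D(u)=\sum_{k>0}\sigma_k^2\,\frac{(1+u^2)^2}{(1+\phi_k-u^2)^2+4u^2}.
\]
For $\phi_k\gg1$, the $k$-th term grows like $u^4$ between the thermal speed and
the phase velocity $\sqrt{\phi_k}$ of plasma waves. This is the law to which
\cite{BBS} attributes power-law tails.

\section{Proof of the results}\label{proof}

Constants may depend on the data, on $T$ and on $R$. They do not depend on $k$, nor
on $\epsilon,\gamma\le1$. We write $M=M_R$, and $\langle\cdot,\cdot\rangle$ for the
integral of a product over all phase space variables. Let $G_t=\Pi f(t)$,
$H_t=H_{G_t}$ and $N_t=N_{G_t}$. In It\^o form, the marginal solves
\begin{equation}\label{eqh}
dh+(u\,\partial_xh+E\,\partial_uh)\,dt+\epsilon\,\partial_uh\,dW
=\big(\epsilon^2D_0\,\partial_u^2h+\gamma(H_t-h)\big)\,dt .
\end{equation}
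By (H1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{field}
\|E\|_\infty^2\le\Big(\sum_k|E_k|\Big)^2\le C\sum_{k\ne0}|\rho_k|^2\le CM^2 .
\end{equation}
We first compute the flux up to a cubic remainder. Then we bound the fluctuations.
Finally we pass to the limit and prove uniqueness.

\subsection{Computation of the self-consistent flux}

The next proposition uses no stability assumption. In this subsection $\|\cdot\|$
is the norm of $L^2(0,R)$, for which $\|p*q\|\le C\|p\|\|q\|$.

\begin{prop}\label{closure}
The residual
\[
Z(t)=\hat h_0(t)-\hat h_0(0)-\gamma\int_0^t\big(\hat H_s-\hat h_0(s)\big)ds
-\epsilon^2\int_0^t\Q[\hat h_0(s)]\,ds
\]
can be written $Z_1+Z_2+Z_3$, where
\[
\|Z_1(t)\|\le CM(t)^2,\qquad
\|Z_2(t)\|\le C\int_0^t\big(M^3+(\gamma+\epsilon^2)M^2\big)ds,
\]
and $Z_3$ is a continuous local martingale in $L^2(0,R)$, starting from $0$, with
quadratic variation at most $C\epsilon^2\int_0^tM^2ds$.
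\end{prop}

\pf Let $p_k$ be the restriction of $\hat h_k$ to $[0,R]$, and $K=\eta p_0$. Then
$p_k$ is $C^1$ in $\eta$, $|p_k|\le1$ and $p_k(0)=\rho_k$. For $k\ne0$, equation
(\ref{eqh}) reads
\begin{equation}\label{pk}
dp_k=\big(k\,\partial_\eta p_k-k\phi_k\rho_kK+c_k\big)dt
-i\epsilon\eta\sum_l\sigma_lp_{k-l}\,d\beta_l,
\end{equation}
with
\[
c_k=-i\eta\sum_{l\ne0,k}E_lp_{k-l}-(\gamma+\epsilon^2D_0\eta^2)p_k,\qquad
\|c_k\|\le C\big(M^2+(\gamma+\epsilon^2)M\big).
\]
For $k=0$ it reads
\begin{equation}\label{p0}
dp_0=\Big(\eta\sum_{k>0}\phi_kj_k-\epsilon^2D_0\eta K+\gamma(\hat H_t-p_0)\Big)dt
-i\epsilon\eta\sum_l\sigma_lp_{-l}\,d\beta_l,
\end{equation}
where $j_k=k(\rho_{-k}p_k-\rho_kp_{-k})$ is the flux that we have to compute.

For $k>0$ we introduce
\[
q_k=p_k*p_{-k},\qquad\|q_k\|\le C\min(M,M^2).
\]
The derivative of $p*q$ equals both $p'*q+p(0)q$ and $p*q'+q(0)p$. Therefore
\[
k\,(\partial_\eta p_k)*p_{-k}-k\,p_k*(\partial_\eta p_{-k})=j_k .
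\]
In other words, the transport terms of (\ref{pk}) contribute exactly $j_k$ to the
drift of $q_k$. The terms $-k\phi_k\rho_kK$ contribute $\phi_kK*j_k$. The cross
variation contributes
\[
-\epsilon^2\sum_l\sigma_l^2(\eta p_{k-l})*(\eta p_{l-k})
=-\epsilon^2\sigma_k^2K*K+O(\epsilon^2M^2).
\]
Let $\simeq$ denote equality up to a drift $O(M^3+(\gamma+\epsilon^2)M^2)$ and a
martingale term with coefficients $O(\epsilon M)$, uniformly in $k$. We have shown
\begin{equation}\label{qk}
dq_k\simeq\big(j_k+\phi_kK*j_k-\epsilon^2\sigma_k^2K*K\big)dt .
\end{equation}

The Volterra operator $\mathcal T_k(K)=(1+\phi_kK*)^{-1}$ exists for every
$K\in L^2(0,R)$ and depends smoothly on $K$. Its derivative in the direction
$\delta K$ is $-\phi_k\mathcal T_k(K)^2\,\delta K*$. When $|K|\le R$, the Neumann
series gives $\|\mathcal T_k(K)\|\le\exp(\phi_1R^2)$, so the first two derivatives
are bounded as well. By (\ref{p0}), $K$ has drift $O(M^2+\gamma+\epsilon^2)$ and
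martingale coefficients $O(\epsilon\min(1,M))$. Apply It\^o's formula to
$P_k=\mathcal T_k(K)q_k$. By the bound on $q_k$, every term containing $dK$ is of
the kind neglected in $\simeq$. Since $\mathcal T_k(K)K=r_k$, (\ref{qk}) yields
\[
dP_k\simeq\big(j_k-\epsilon^2\sigma_k^2K*r_k\big)dt .
\]
Now $\phi_kK*r_k=K-r_k$ and $\sum\phi_k<\infty$. With
$Z_1=\eta\sum_{k>0}\phi_kP_k$ we obtain
\[
\eta\sum_{k>0}\phi_kj_k\,dt\simeq dZ_1+\epsilon^2\big(D_0\eta K+\Q[p_0]\big)dt .
\]
We insert this in (\ref{p0}). Since $Z_1(0)=0$, the proposition follows.\cqfd

The bounds on $\mathcal T_k$ also show that $\Q$ is Lipschitz on
$\{|p|\le1\}\subset L^2(0,R)$.

\medskip\noindent{\bf Proof of Theorem \ref{th2} (ii).}
By H\"older's inequality, (\ref{cond}) implies
$\epsilon^2\int_0^{T/\epsilon^2}M^2dt\to0$. So
$\int_0^T\|Z(\tau/\epsilon^2)\|d\tau\to0$ in probability. The functions
$p^\epsilon(\tau)=\hat h_0(\tau/\epsilon^2)$ satisfy
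\[
p^\epsilon(\tau)=\hat H^0+\int_0^\tau\Q[p^\epsilon]\,d\tau'+Z(\tau/\epsilon^2).
\]
By Gronwall's lemma they form a Cauchy family in $L^1(0,T;L^2(0,R))$, in
probability. The limit solves the equation. Uniqueness holds because $\Q$ is
Lipschitz.\cqfd

\subsection{Energy of the fluctuations}

From now on we assume (H3), and we treat two cases together:
\[
\mbox{(I)}\quad\gamma=\epsilon^\alpha,\ \ T_\epsilon=T\epsilon^{-2};\qquad\qquad
\mbox{(II)}\quad\gamma=0,\ \ T_\epsilon=\epsilon^{-\alpha},\ \ T=1 .
\]
In both cases we set
\[
V=\epsilon^{2-\alpha},\qquad L=(\log\epsilon)^2,\qquad\bar V=LV .
\]
Let $\Phi_{s,t}$ be the flow of (\ref{car}). It preserves $dx\,du$ and does not act
on $\mu$. Let
\[
\nu_t(ds)=\ee^{-\gamma t}\delta_0(ds)+\gamma\ee^{-\gamma(t-s)}{\bf 1}_{0<s<t}\,ds
\]
be the law of the last collision time. Duhamel's formula reads
\begin{equation}\label{duhamel}
f(t)=\int G_s\circ\Phi_{s,t}^{-1}\,\nu_t(ds).
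\end{equation}
In particular $0\le G_t\le\|F^0\|_\infty$. Since $G_t$ has mass one, we get
$H_t\le C$ and $N_t(a)\le C(1+a)^{-3/2}$. We compare $f(t)$ with
\[
\tilde G_t=\int G_s\,\nu_t(ds),\qquad\mbox{which solves}\quad
\partial_t\tilde G_t=\gamma(G_t-\tilde G_t).
\]
Let $\tilde H_t$ be the marginal of $\tilde G_t$, and define
\[
g=h-\tilde H_t,\qquad J=\int uh\,du,\qquad
\mathcal U=\frac12\sum_{k\ne0}\phi_k|\rho_k|^2,\qquad
\Theta=\langle g,a\rangle+\mathcal U .
\]
A \emph{flight} is a quadruple $(s,t,x,u)$ with $0\le s\le t$. We write
$\Phi_{s,t}(x,u)=(X,U)$, $a_0=u^2/2$, $a_1=U^2/2$, and
\[
\vartheta=\int_{a_0}^{a_1}\big(H_s(a_0)-H_s(b)\big)db
=\int_{a_0}^{a_1}(a_1-z)N_s(z)\,dz\ \ge0 .
\]

\begin{lemme}\label{gardner}
For every $C^1$ function $\psi(a)$ with bounded derivative,
\begin{equation}\label{flight}
\langle g(t),\psi\rangle=\int\nu_t(ds)\iint dx\,du\int_{a_0}^{a_1}db\int_{a_0}^b
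\psi'(b)N_s(z)\,dz .
\end{equation}
In particular $\langle g,a\rangle=\int\nu_t(ds)\iint\vartheta\,dx\,du\ge0$. Moreover
\[
\|(1+|u|)g\|_{L^2}^2+\|g\|_{L^1}^2+M^2\le C\Theta,\qquad\|J\|_{L^1}^2\le2\Theta .
\]
\end{lemme}

\pf By (\ref{duhamel}), $\langle g,\psi\rangle$ is the integral of
$H_s(a_0)(\psi(a_1)-\psi(a_0))$ against $\nu_t(ds)\,dx\,du$. The function
$\Psi(a)=-\int_a^\infty H_s\psi'$ is integrable in $u$, because $G_s$ has finite
energy. Since the flow preserves measure, $\Psi(a_1)-\Psi(a_0)$ has integral zero.
Subtracting it gives (\ref{flight}).

As $N_s$ is nonincreasing,
\[
|H_s(a_0)-H_s(a_1)|^2=2\int_{a_0}^{a_1}\big(H_s(a_0)-H_s(b)\big)N_s(b)\,db
\le2N_s(\min(a_0,a_1))\,\vartheta .
\]
If $a_1>a_0$, the convexity of $H_s$ in $a$ also gives
$(a_1-a_0)(H_s(a_0)-H_s(a_1))\le2\vartheta$. In all cases, therefore,
\[
(1+a_1)|H_s(a_0)-H_s(a_1)|^2\le C\vartheta .
\]
Now $g=\int(H_s\circ\Phi_{s,t}^{-1}-H_s)\,\nu_t(ds)$, so Jensen's inequality gives
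the weighted $L^2$ bound. The bounds on $\|g\|_{L^1}$ and $M$ follow by the
Cauchy--Schwarz inequality in $u$.

The proof of $\langle g,a\rangle\ge0$ still works if $\Phi_{s,t}$ is followed by a
shear $(x,u)\mapsto(x,u-c(x))$ with $c$ bounded. This yields
$\langle g,a\rangle\ge\int(cJ-c^2\rho/2)\,dx$. We take
$c=\|J\|_{L^1}\operatorname{sign}J$.\cqfd

Let $\mathcal W=\langle f,e\rangle+\mathcal U$ be the total energy, and
$W_1=\mathcal W(0)+D_0T+1$. We stop at
\[
t_*=\min\big(T_\epsilon,\ \inf\{t:\ \Theta(t)\ge\bar V\mbox{ or }\mathcal W(t)\ge W_1\}\big).
\]
Let $\K$ be the set of probability densities $F(e)$ such that
\[
F\le\|F^0\|_\infty,\qquad\int eF\,d\xi\le W_1,\qquad
\int\min(F,c)\,d\xi\ge\int\min(F^0,c)\,d\xi\ \ \mbox{for all }c>0 .
\]
This set is convex and weakly compact in $L^1$. Its elements have unbounded
support, because $c^{-1}\int\min(F^0,c)\,d\xi\to\infty$ as $c\to0$. So Lemma
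\ref{penrose} applies to $\K$.

\begin{lemme}\label{stop}
For $t\le t_*$ we have $G_t,\tilde G_t\in\K$. Moreover $\PP(t_*=T_\epsilon)\to1$,
and in case (I)
\[
\epsilon^2\,\E\int_0^{t_*}(\Theta/V)^2dt\le C .
\]
\end{lemme}

\pf Let $I(t)=\int\min(G_t,c)\,d\xi$. Concavity and (\ref{duhamel}) give
$I(t)\ge\int I(s)\nu_t(ds)$. Hence $I(t)\ge I(0)$ by Gronwall's lemma, and the
first claim follows.

Let $dY=\epsilon\int J\,dW\,dx$. From (\ref{eqh}) and the equation for $\tilde G_t$,
\[
d\langle g,a\rangle=\Big(\int EJ\,dx+\epsilon^2D_0-\gamma\langle g,a\rangle\Big)dt+dY,
\qquad\frac{d\mathcal U}{dt}=-\int EJ\,dx-2\gamma\,\mathcal U .
\]
The work of $E$ cancels in the sum. Since $\Pi$ preserves $\langle f,e\rangle$, we
obtain
\[
d\Theta=(\epsilon^2D_0-\gamma\Theta-\gamma\,\mathcal U)\,dt+dY,\qquad
d\mathcal W=(\epsilon^2D_0-2\gamma\,\mathcal U)\,dt+dY .
\]
By Lemma \ref{gardner}, the quadratic variation of $Y$ grows at rate at most
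$4D_0\epsilon^2\Theta$. So $\E Y(t_*)^2\le C\bar V$, and
$\PP(\mathcal W(t_*)\ge W_1)\to0$.

In case (II), $\E\Theta(t_*)\le D_0V$, so $\PP(\Theta(t_*)\ge\bar V)\to0$. In case
(I) we have $\epsilon^2=\gamma V$. The drift of $\exp(\Theta/4D_0V)$ is then at most
\[
\gamma\Big(\frac14-\frac\Theta{8D_0V}\Big)\exp\Big(\frac\Theta{4D_0V}\Big)\le C\gamma .
\]
Thus $\PP(\Theta(t_*)\ge\bar V)\le(1+C\gamma T_\epsilon)\ee^{-L/4D_0}\to0$. Finally
the drift of $\Theta^2$ is at most
$\gamma(6D_0V\Theta-2\Theta^2)\le\gamma(CV^2-\Theta^2)$, which gives the last
bound.\cqfd

\subsection{Velocity averages}

The bound $M^2\le C\bar V$ makes the cubic remainder negligible only for
$\alpha<2/3$, which is the Dupree threshold. To cross it, we show that $M$ is much
smaller on average in time.

\begin{prop}\label{average}
Let $m^2=\bar V(\bar V+\gamma^2)^{1/3}+\epsilon^2$. For $\epsilon$ small,
\[
\E\int_0^{t_*}M^2dt\le CT_\epsilon\,m^2 .
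\]
\end{prop}

\pf Let $S=c_0(\bar V+\gamma^2)^{-1/3}$, with $c_0\le1$ to be fixed. For $\epsilon$
small we have $S\ge R$, and $\gamma S$, $\epsilon^2S^3$ and $\bar VS^2$ are at most
$1$. In this proof $\|\cdot\|$ is the norm of $L^2(du)$, and
$[q]^2=\int_{|\zeta|\le2S}|\hat q(\zeta)|^2d\zeta$. Fix $k\ne0$ and $|\eta|\le R$,
and put $\ell=S/|k|$.

\emph{A linear estimate.} For $F\in\K$, let $q(t)$ solve
\begin{equation}\label{lin}
\partial_tq+iku\,q=ik\phi_k\Big(\int q\,du\Big)\partial_uH_F,\qquad q(0)=q^0 .
\end{equation}
We claim that
\begin{equation}\label{kato}
\int_0^\ell|\hat q(t,\eta)|^2dt\le\frac C{|k|}\,[q^0]^2 .
\end{equation}
By conjugation we may take $k>0$. Then
\[
\hat q(t,\eta)=\hat q^0(\eta+kt)-k\phi_k\int_0^tK_F(\eta+k(t-s))\,\hat q(s,0)\,ds .
\]
For $\eta=0$ this says that $r(\zeta)=\hat q(\zeta/k,0)$ solves
$r+\phi_kK_F*r=\hat q^0$ on $[0,S]$. Since $|\mathcal E_k|\ge c$ on the closed half
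plane, Plancherel's theorem gives $\|r\|_{L^2(0,S)}\le C[q^0]$. For general $\eta$
we conclude by Young's inequality and (\ref{radon}).

\emph{The nonlinear equation.} Fix a time $t_0$. On $[t_0,t_0+\ell]$ and before
$t_*$, the function $g_k=h_k$ solves (\ref{lin}) with $F=\tilde G_{t_0}$ and with a
source $B_k\,dt+\sum_l\Sigma_{kl}\,d\beta_l$, where
\begin{align*}
B_k&=-\partial_u(Eg)_k-E_k\,\partial_u(\tilde H_t-\tilde H_{t_0})-\gamma g_k
+\epsilon^2D_0\,\partial_u^2g_k,\\
\Sigma_{kl}&=-\epsilon\sigma_l\,\partial_uh_{k-l}.
\end{align*}
By (\ref{radon}), $\|\partial_u\tilde H_t\|\le C$ and
$\|\partial_u(\tilde H_t-\tilde H_{t_0})\|\le C\gamma S$. Therefore
\[
[B_k]\le b_k:=CS\big(\|(Eg)_k\|+\gamma|E_k|\big)+CS^{-1}\|g_k\| .
\]
Since $\|g\|_{L^2(\T\times\R)}^2\le C\bar V$ before $t_*$,
\[
S\sum_kb_k^2\le Cc_0^3\|E\|_\infty^2+C\bar V/S,\qquad
\sum_{k,l}[\Sigma_{kl}]^2\le C\epsilon^2(1+S^2\bar V)\le C\epsilon^2 .
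\]
We extend $g_k$ and the sources by zero outside $[0,t_*]$, and we take
$\tilde G_{t_0}=F^0$ for $t_0<0$. The solution operator of (\ref{lin}) is known at
time $t_0$. So we may use Duhamel's formula, with Minkowski's inequality for the
drift and It\^o's isometry for the noise. Together with (\ref{kato}) this gives
\[
\E\int_{t_0}^{t_0+\ell}|\hat g_k(t,\eta)|^2dt\le\frac C{|k|}\,
\E\Big(\|g_k(t_0)\|^2+\int_{t_0}^{t_0+\ell}\big(\ell\,b_k^2+\sum_l[\Sigma_{kl}]^2\big)dt\Big).
\]
We integrate over $t_0\in(-\ell,T_\epsilon)$, divide by $\ell$ and sum over $k$:
\[
\E\int_0^{t_*}\sum_{k\ne0}|\hat h_k(t,\eta)|^2dt\le
CT_\epsilon\Big(\frac{\bar V}S+\epsilon^2\Big)+Cc_0^3\,\E\int_0^{t_*}\|E\|_\infty^2dt .
\]
Here $C$ does not depend on $c_0$. Take $\eta=0$ first. By (\ref{field}), the last
term, which is finite, is absorbed by the left side if $c_0$ is small. We then
insert the resulting bound on $E$ and integrate over $|\eta|\le R$.\cqfd

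Up to powers of $L$, we have
$m^2\le\epsilon^{4(2-\alpha)/3}+\epsilon^{2-\alpha/3}$. Hence, for some $\delta>0$
and $\epsilon$ small,
\begin{gather}
m^2\le\epsilon^\delta V,\qquad m^2\bar V^{1/2}\le\epsilon^{2+\delta}
\qquad\mbox{if }0<\alpha<10/11,\label{exp1}\\
m\le\epsilon^\delta\gamma\qquad\mbox{in case (I), if }0<\alpha<4/5 .\label{exp2}
\end{gather}
We now combine Propositions \ref{closure} and \ref{average} with (\ref{exp1}) and
the bound $M^2\le C\bar V$. In both cases we find, in probability,
\begin{equation}\label{small}
\frac1{T_\epsilon}\int_0^{T_\epsilon}\|Z_1\|_{L^2(0,R)}\,dt
+\sup_{t\le T_\epsilon}\|Z_2+Z_3\|_{L^2(0,R)}=o(\epsilon^2T_\epsilon).
\end{equation}
Indeed, the terms $Z_1$, $Z_2$ and $Z_3$ are of order at most $m^2$,
$T_\epsilon m^2(\bar V^{1/2}+\gamma+\epsilon^2)$ and
$(\epsilon^2T_\epsilon)^{1/2}m$ respectively, while $\gamma V\le\epsilon^2$ and
$V\le C\epsilon^2T_\epsilon$.

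\medskip\noindent{\bf Proof of Theorem \ref{th2} (i).}
In case (II) we have $\tilde H_t=H^0$. So $|\hat h_0(s)-\hat H^0|\le C\bar V^{1/2}$
before $t_*$, and $\Q[\hat h_0(s)]\to\Q[\hat H^0]$ uniformly in $s$. We divide
(\ref{small}) by $\epsilon^2T_\epsilon$. The result follows from Parseval's formula
and the last claim of Lemma \ref{penrose}.\cqfd

\subsection{Passage to the SHE model}

We are now in case (I), with $\alpha<4/5$. By the equation for $\tilde G_t$,
\[
Z(t)=\hat g_0(t)+\gamma\int_0^t\hat g_0\,ds-\epsilon^2\int_0^t\Q[\hat h_0]\,ds .
\]
Before $t_*$ we have $|\hat g_0|\le C\bar V^{1/2}$ and $\|Z_1\|\le C\bar V$. So
(\ref{small}) gives, for every $R$ and in probability,
\begin{equation}\label{flux}
\sup_{t\le T_\epsilon}\Big\|\gamma\int_0^t\hat g_0\,ds
-\epsilon^2\int_0^t\Q\big[\widehat{\tilde H_s}\big]ds\Big\|_{L^2(0,R)}\to0 .
\end{equation}
This determines the flux of the marginal only. To recover the evolution of
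$\tilde G_t$, we express both quantities through the energy jumps $a_1-a_0$, which
do not depend on $\mu$.

We give the flights with $t\le T_\epsilon$ the measure
$d\pi=\gamma\,dt\,\nu_t(ds)\,dx\,du$. Let $\varphi,\psi\in C_c^\infty([0,R))$.
Formula (\ref{flight}) gives
\begin{equation}\label{Fpsi}
\gamma\int_0^{t_1}\langle g,\psi\rangle\,dt
=\int_{t\le t_1}d\pi\int_{a_0}^{a_1}db\int_{a_0}^b\psi'(b)N_s(z)\,dz .
\end{equation}
Next, $\frac d{dt}\langle\tilde G_t,\varphi\rangle
=\gamma\langle f(t)-\tilde G_t,\varphi\rangle$. We repeat the proof of
(\ref{flight}) for each $\mu$, and then integrate against $\mu\,d\mu$. This gives
\begin{equation}\label{Fphi}
\langle\tilde G_{t_1}-F^0,\varphi\rangle
=\int_{t\le t_1}d\pi\int_{a_0}^{a_1}db\int_{a_0}^b\Gamma[G_s](z,b)\,dz,
\end{equation}
where
\[
\Gamma[F](z,b)=\int_0^\infty F(z+\mu)\,\partial_\mu\big(\mu\,\varphi'(b+\mu)\big)d\mu .
\]
We have used the identity
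\[
\int_0^\infty\big(F(a_0+\mu)-F(b+\mu)\big)\varphi'(b+\mu)\,\mu\,d\mu
=\int_{a_0}^b\Gamma[F](z,b)\,dz,
\]
which has no boundary term because the weight vanishes at $\mu=0$. Both
$\Gamma[F](z,b)$ and $N_F(z)$ are jointly continuous in $(F,z,b)$, for the weak
topology of $\K$.

The inner double integrals in (\ref{Fpsi}) and (\ref{Fphi}) are bounded by
$C\Delta_R$, where
\[
\Delta_R={\bf 1}_{\{\min(a_0,a_1)\le R\}}\min(1,|a_1-a_0|^2).
\]
Before $t_*$ we have $N_s\ge n(R+1)$ on $[0,R+1]$, and hence
\begin{equation}\label{DeltaR}
\Delta_R\le C\vartheta .
\end{equation}
In particular $|\langle G_t-\tilde G_t,\varphi\rangle|\le C\Theta\le C\bar V$. We
call a flight \emph{short} if $t-s\le L/\gamma$ and $|a_1-a_0|\le1/L$, and
\emph{long} otherwise.

\begin{lemme}\label{long}
For every $R$, $\int_{\rm long}\Delta_R\,d\pi\to0$ in probability.
\end{lemme}

\pf By Lemma \ref{stop} we may restrict ourselves to $t\le t_*$. For given $s,t$,
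the set of $(x,u)$ with $\min(a_0,a_1)\le R$ has measure at most $C$. So the flights
with $t-s>L/\gamma$ contribute at most $C\gamma T_\epsilon\ee^{-L}$, which tends to
$0$.

Call $t$ bad if $\int_{(t-L/\gamma)_+}^t\|E\|_\infty\,dt'>L^{-2}$. By the
Cauchy--Schwarz inequality, (\ref{field}) and Proposition \ref{average}, the bad
times have expected measure at most $CT_\epsilon L^6m^2/\gamma^2$. By
(\ref{DeltaR}) and Lemma \ref{gardner}, each unit of time contributes at most
$C\gamma\bar V=CL\epsilon^2$. So the expected contribution of the bad times is at
most $CL^7m^2/\gamma^2$. It tends to $0$ by (\ref{exp2}).

For the remaining long flights with $\Delta_R\ne0$, we have $|U-u|\ge c/L$ and
$|U-u|\ge|u|-\sqrt{2R}$. The field $E$ accounts for at most $L^{-2}$ in $U-u$. Hence
\[
\Big|\epsilon\int_s^tdW(t',X_{t'})\Big|\ge c\,(1+|u|)/L .
\]
For a fixed flight, this stochastic integral is a centered Gaussian variable, by
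L\'evy's theorem. Its variance is $2D_0\epsilon^2(t-s)\le2D_0VL$. So the inequality
has probability at most $2\exp(-c(1+|u|)^2/VL^3)$. The integral of this bound
against $\pi$ tends to $0$.\cqfd

\noindent{\bf Proof of Theorem \ref{th1}.}
Fix a large $\Lambda$. By Lemmas \ref{stop} and \ref{long} and a diagonal argument,
there are events $\Omega_\epsilon$ with
$\liminf\PP(\Omega_\epsilon)\ge1-C/\Lambda$ on which
\begin{itemize}
\item[--] $t_*=T_\epsilon$ and $\int_0^T(\Theta(\tau/\epsilon^2)/V)^2d\tau\le\Lambda$;
\item[--] for every $R$, the convergences in (\ref{flux}) and in Lemma \ref{long}
are uniform.
\end{itemize}
Take any sequence $\epsilon\to0$ and any sample points in $\Omega_\epsilon$. The
argument is now deterministic.

Let $\A^\epsilon$ be the image of $\frac12(a_1-a_0)^2{\bf 1}_{\rm short}\,d\pi$
under the map $(s,t,x,u)\mapsto(\epsilon^2t,a_0)$. By (\ref{DeltaR}), for every
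interval $I$,
\[
\A^\epsilon(I\times[0,R])\le C\int_I\frac{\Theta(\tau/\epsilon^2)}V\,d\tau
\le C(\Lambda|I|)^{1/2}.
\]
Together with (\ref{Fphi}) and Lemma \ref{long}, this shows that the paths
$\tau\mapsto\tilde G_{\tau/\epsilon^2}$ are asymptotically equicontinuous in the
compact metrizable set $\K$. Along a subsequence they converge uniformly to some
$F\in C([0,T];\K)$, and so do the paths $G_{\tau/\epsilon^2}$. We may also assume
that $\A^\epsilon$ converges vaguely to a measure $\A$. This measure gives no mass
to any single time.

On short flights, $\epsilon^2(t-s)$ and $a_1-a_0$ tend to $0$ uniformly. So
(\ref{Fpsi}) and (\ref{Fphi}) become
\begin{align}
\lim\ \gamma\int_0^{\tau/\epsilon^2}\langle g,\psi\rangle\,dt
&=\iint_{\tau'\le\tau}\psi'(a)\,N_{F_{\tau'}}(a)\,d\A(\tau',a),\label{L1}\\
\langle F_\tau-F^0,\varphi\rangle
&=\iint_{\tau'\le\tau}\Gamma[F_{\tau'}](a,a)\,d\A(\tau',a).\label{L2}
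\end{align}
On the other hand, let $\psi$ be an even Schwartz function of $u$ with $\hat\psi$
compactly supported. Then (\ref{flux}) and Lemma \ref{penrose} give
\begin{equation}\label{L3}
\lim\ \gamma\int_0^{\tau/\epsilon^2}\langle g,\psi\rangle\,dt
=\int_0^\tau\!\!\int_\R\partial_a\psi\;N_{F_{\tau'}}\,u^2D_{F_{\tau'}}(u)\,du\,d\tau' .
\end{equation}
By (\ref{flight}), the quantity under the limit is at most
$C\Lambda^{1/2}\|\partial_a\psi\|_\infty$. The right side is at most
$C\|\partial_a\psi\|_\infty$. Since
$\|\partial_a\psi\|_\infty\le\|\partial_u^2\psi\|_\infty$, formula (\ref{L3})
extends by density to all $\psi\in C_c^\infty([0,\infty))$ in the variable $a$.

We compare (\ref{L1}) with (\ref{L3}). The function $N_{F_\tau}(a)$ is continuous
and positive. Therefore $\A$ is the image of $u^2D_{F_\tau}(u)\,du\,d\tau$ under
$u\mapsto u^2/2$. In words, the mean square jump of the electrons between two
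collisions has exactly its quasilinear value. By (\ref{coef}),
\[
\int_\R\Gamma[F](a,a)\,u^2D_F(u)\,du=\int_0^\infty F\,\partial_e(A_F\,\partial_e\varphi)\,de .
\]
So (\ref{L2}) is (\ref{weak}), and $F$ is a weak solution.

This solution is unique by Proposition \ref{unique} below. Hence
$G_{\tau/\epsilon^2}$ and $\tilde G_{\tau/\epsilon^2}$ converge to it in
$C([0,T];\K)$, uniformly on $\Omega_\epsilon$. Letting $\Lambda\to\infty$ gives
convergence in probability. The first statement of the theorem follows from
$\langle f,\varphi\rangle=\langle G_t,\varphi\rangle$. The second follows from
$\|h-\tilde H_t\|_{L^2}^2\le C\bar V$ and the continuity of $F\mapsto H_F$.\cqfd

\subsection{Uniqueness for the limit equation}

\begin{prop}\label{unique}
Under (H1)--(H3), equation (\ref{she}) has at most one weak solution on $[0,T]$.
\end{prop}

\pf Lemma \ref{penrose} applies to the range of a weak solution $F$. Seen as a
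radial function on $\R^5$, $F$ solves
\[
\partial_\tau F=\nabla\cdot(\kappa_F\nabla F)
\]
in the sense of distributions. Here $\kappa_F(\xi)=A_F/(2e\varrho)$ is the mean of
$\omega_1^2D_F(|\xi|\omega_1)$ over $\omega\in\mathbb S^4$, and $\kappa_F\nabla F$
stands for $\nabla(\kappa_FF)-F\nabla\kappa_F$. By Lemma \ref{penrose},
\[
c\le\kappa_F\le C,\qquad|\nabla\kappa_F|\le C|\xi|^{-1/2}.
\]
Let $F_\delta$ be the convolution of $F$ with a mollifier $\chi_\delta$ on $\R^5$.
It solves $\partial_\tau F_\delta=\nabla\cdot(\kappa_F\nabla F_\delta+\mathcal R_\delta)$,
where $\mathcal R_\delta$ is the Friedrichs commutator
\[
\mathcal R_\delta(\xi)=\int\Big[\big(\kappa_F(\xi')-\kappa_F(\xi)\big)\nabla\chi_\delta(\xi-\xi')
-\chi_\delta(\xi-\xi')\nabla\kappa_F(\xi')\Big]F(\xi')\,d\xi' .
\]
It is bounded in $L^2$ uniformly in $\delta$ and $\tau$. For $|\xi|\le2$ this comes
from $F\in L^\infty$ and $\nabla\kappa_F\in L^2_{\rm loc}$. Elsewhere it comes from
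$F\in L^2$ and the boundedness of $\nabla\kappa_F$. The energy estimate for
$F_\delta$ then gives $\nabla F\in L^2((0,T)\times\R^5)$.

So $F$ is an energy solution of a uniformly parabolic equation. Let
$\zeta=(1+|\xi|^2)^{3/2}$, so that $|\nabla\zeta|\le C\zeta$ and, by (H3),
$\zeta F^0\in L^2$. We test the equation with $\min(\zeta,n)^2F$ and let
$n\to\infty$. This gives $\zeta F\in L^\infty_\tau L^2_\xi$ and
$\zeta\nabla F\in L^2_\tau L^2_\xi$.

Let $F,F'$ be two weak solutions. Since $1/\zeta\in L^2(\R^5)$, estimate
(\ref{radon}) and Lemma \ref{penrose} give
\[
\|\kappa_F-\kappa_{F'}\|_\infty\le C\|K_F-K_{F'}\|_{L^1}\le C\|\zeta(F-F')\|_{L^2}.
\]
The weighted energy estimate for the difference is therefore
\[
\frac d{d\tau}\|\zeta(F-F')\|_{L^2}^2\le
C\big(1+\|\zeta\nabla F'\|_{L^2}^2\big)\|\zeta(F-F')\|_{L^2}^2 .
\]
Gronwall's lemma yields $F=F'$.\cqfd

\end{document}
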